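\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assum}{Assumption}
\newcommand{\var}{\mathrm{var}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\sd}{\,\triangle\,}

\title{Quantile covariances and maximum score estimation\\ in growing dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we find the limiting behavior of Manski's maximum score estimator when the number of regressors $p$ tends to infinity and $p/n\to0$. Earlier results in this regime are bounds on the rate of convergence. We split the criterion into a drift and a process of sample quantile covariances, and compare the maxima of that process with those of L\'evy's Brownian motion. For regressors that are affine images of independent variables, and errors with heteroscedasticity of unknown form, we show that the norm of the estimation error is asymptotic to $\sigma(p/n)^{1/3}$, with $\sigma$ in closed form. The error vector is asymptotically Gaussian. In particular, under a mild condition on the design, all but a vanishing fraction of the coefficients are asymptotically normal at the rate $n^{1/3}p^{1/6}$. In Gaussian index models every slope contrast is. The constant $\sigma$ can be estimated without smoothing. We also obtain the exact excess risk of the half-space with the fewest training errors, and show that its in-sample gain is three times its out-of-sample loss.
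\end{abstract}

\section{Introduction}

The maximum score estimator (Manski, 1975, 1985) has been studied for fifty years, in two literatures. In econometrics, it is the quantile regression estimator for a binary response, and it permits heteroscedasticity of unknown form. In learning theory, its median version is the half-space that makes the fewest training errors. For a fixed number $p$ of regressors, Kim and Pollard (1990) showed that it converges at the rate $n^{1/3}$ to the maximizer of a Gaussian process with a quadratic drift. This limit is not normal, and the ordinary bootstrap does not estimate it (Abrevaya and Huang, 2005). Later developments include Seo and Otsu (2018) for dependent data, Cattaneo et al.\ (2020) for a corrected bootstrap, and Horowitz (1992) and Liu et al.\ (2026), who obtain normal limits by changing the criterion.

Much less is known when $p$ grows with $n$. The risk bounds of Massart and N\'ed\'elec (2006) apply, and Mukherjee et al.\ (2021), the work closest to ours, derived upper bounds on the estimation error together with minimax lower bounds. In the regular case their rate is $(p/n)^{1/3}$, up to a logarithmic factor. Boucheron and Massart (2011) proved concentration inequalities for the in-sample gain. To our knowledge, neither a limiting distribution nor the leading constant of the error or the risk has been established. The relation between the in-sample gain and the out-of-sample loss, on which the calibration of penalties depends, has also been open for classification; see Arlot (2019). The exact theory for high-dimensional robust and logistic regression (El Karoui et al., 2013; Sur and Cand\`es, 2019) relies on convexity, which the score criterion lacks.

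We answer these questions for every $p$ with $p\to\infty$ and $p/n\to0$, when the regressors are affine images of independent variables. Let $\tau$ be the quantile level, $\Gamma$ the second moment matrix of the regressors, $f_0$ the density of the true index at zero, and $g_0$ the average curvature of the population criterion. Our main result says that, in a sense made precise in Section 3,
\begin{equation}\label{main}
n^{1/3}p^{1/6}(\widehat\theta-\theta_0)\approx N(0,\sigma^2\Gamma^{-1}),
\qquad
\sigma=\Big(\frac{27}{16\pi}\Big)^{1/6}\Big\{\frac{(\tau-\tau^2)f_0}{g_0^2}\Big\}^{1/3}.
\end{equation}

The score criterion is related to the quantile covariance of Li, Li and Tsai (2015). Their measure rests on the fact that a conditional quantile is constant exactly when its exceedance indicator is independent of the covariates. We use this fact to write the noise in the score criterion as a process of sample quantile covariances whose law does not depend on the error distribution. We then show that the maxima of this process agree with those of L\'evy's Brownian motion, which on a sphere is a mixed spherical spin glass. The link between such fields and spin glasses is known (Klimovsky, 2012). Our numerical constant agrees with the replica calculation of M\'ezard and Parisi (1992) for a particle in a Brownian potential, and we derive it from the ground state formula of Chen and Sen (2017) and Jagannath and Tobasco (2017). Other borrowed arguments are credited where they are used.

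Section 2 introduces the covariance process and studies its maxima. Section 3 gives the size of the estimation error, its limiting distribution and a standard error. Section 4 works out two examples, and Section 5 discusses what remains open. The Appendix contains the proofs.

\section{Covariances}
\subsection{The score criterion and quantile covariance}

Fix $0<\tau<1$, and consider the latent quantile regression
\begin{equation}\label{model}
Y^*=V+\theta_0^\top X+e,\qquad P(e<0\mid V,Z)=\tau,
\end{equation}
where $X=(1,Z^\top)^\top\in R^p$. The coefficient of the scalar regressor $V$ is set to one to fix the scale. We observe $n$ independent copies of $(Y,V,Z)$, where $Y=I(Y^*\ge0)$. With $\psi_\tau(w)=\tau-I(w<0)$, the score $\psi_\tau(Y^*)=Y-(1-\tau)$ is observable. For an open half-space $A$ of $R^p$, possibly empty or the whole space, let
\[
S_n(A)=\frac1n\sum_{i=1}^n\psi_\tau(Y_i^*)I_A(V_i,Z_i)
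\qquad\text{and}\qquad S(A)=ES_n(A).
\]
The maximum score estimator maximizes $S_n$. When $\tau=1/2$, the misclassification rate of $A$ equals $P(Y=1)-2S(A)$.

Let $T=V+\theta_0^\top X$, $A_0=\{T>0\}$ and $m(t,Z)=E\{\psi_\tau(Y^*)\mid T=t,Z\}$. The distribution of the data may change with $n$. The letters $c$ and $C$ denote positive constants that do not depend on $n$, and $\|\cdot\|$ is the Euclidean norm.

\begin{assum}\label{a1}
We have $p\to\infty$ and $p/n\to0$. Moreover, $X=LU$ for a nonsingular matrix $L$, where $U_1=1$ and $U_2,\ldots,U_p$ are independent with mean zero, variance one and $EU_j^4\le C$.
\end{assum}

\begin{assum}\label{a2}
Given $Z$, the index $T$ has a density $f(\cdot|Z)$. There is a function $a(Z)$ with values in $[0,C]$ such that, for all $t$,
\[
f(t|Z)\le C,\qquad |f(t|Z)-f(0|Z)|\le C|t|,\qquad |m(t,Z)-a(Z)t|\le Ct^2 .
\]
In addition, $\sup_nP\{a(Z)f(0|Z)\le x\}\to0$ as $x\downarrow0$.
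\end{assum}
\noindent
Assumption \ref{a1} covers Gaussian regressors with any mean and any nonsingular covariance matrix, and it allows discrete regressors. The condition on $m$ holds if the conditional density of $e$ is bounded and is Lipschitz in its argument and in $V$. In that case $a(Z)$ is this density at zero when $T=0$. Its dependence on $Z$ is not otherwise restricted. Define
\[
f_0=Ef(0|Z),\qquad g_0=E\{a(Z)f(0|Z)\},\qquad H=E\{a(Z)f(0|Z)UU^\top\},
\]
and let $\Gamma=E(XX^\top)=LL^\top$ and $\|\theta\|_\Gamma^2=\theta^\top\Gamma\theta$.

The half-space $\{V+\theta^\top X>0\}$ equals $A(u)=\{T+u^\top U>0\}$ with $u=L^\top(\theta-\theta_0)$, so that $\|u\|=\|\theta-\theta_0\|_\Gamma$. For a function of half-spaces, we write $u$ in place of the argument $A(u)$. Let $\zeta_i=|\psi_\tau(Y_i^*)-\psi_\tau(e_i)|\in\{0,1\}$, and put
\[
Q_n(A)=\frac1n\sum_{i=1}^n\psi_\tau(e_i)(I_A-I_{A_0})(V_i,Z_i),\qquad
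D_n(A)=\frac1n\sum_{i=1}^n\zeta_iI_{A\sd A_0}(V_i,Z_i),
\]
and $D(A)=ED_n(A)$. The $\tau$th quantile of $e$ is zero. Hence $Q_n(A)$ is a sample version of the quantile covariance $\mathrm{qcov}_\tau\{e,I_A-I_{A_0}\}$ of Li, Li and Tsai (2015).

\begin{lemma}\label{lem1}
Under Assumptions \ref{a1} and \ref{a2}, the following statements hold.

(i) The $\psi_\tau(e_i)$ are i.i.d.\ with mean zero and variance $\tau-\tau^2$, and they are independent of the regressors. Moreover,
\[
S_n(A)-S_n(A_0)=Q_n(A)-D_n(A)\quad\text{and}\quad S(A_0)-S(A)=D(A).
\]

(ii) $|D(u)-u^\top Hu/2|\le C\|u\|^3$ and $D(u)\ge c\min(\|u\|^2,1)$. If $A$ is not of the form $A(u)$, then $D(A)\ge c$.

(iii) The numbers $f_0$, $g_0$ and the eigenvalues of $H$ lie in $[c,C]$, and the Frobenius norm of $H-g_0I_p$ is at most $C$.
\end{lemma}
\noindent
By part (i), the error distribution affects only the drift $D_n$. By part (iii), the curvature of the drift is close to $g_0$ in all but a few directions.

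\subsection{Maxima of sample quantile covariances}

Let $r=(p/n)^{1/3}$ and $\epsilon_n=(p/n)\log(n/p)$, so that $\epsilon_n=o(r^2)$. We write $E_X$ for expectation given the regressors. The next lemma controls the oscillation of $Q_n$ with no factor $\log(n/p)$ in the leading term.

\begin{lemma}\label{lem2}
Under Assumptions \ref{a1} and \ref{a2}, $\sup_A|Q_n(A)|=o_p(1)$. Furthermore, with probability tending to one,
\begin{equation}\label{drift}
|D_n(A)-D(A)|\le C[\{D(A)\epsilon_n\}^{1/2}+\epsilon_n]\quad\text{for all }A,
\end{equation}
and, for all $\epsilon_n\le s\le R$,
\begin{equation}\label{mod}
E_X\sup_{\|u\|,\|\tilde u\|\le R,\ \|u-\tilde u\|\le s}|Q_n(u)-Q_n(\tilde u)|
\le C\Big\{\frac{ps\log(3R/s)}{n}\Big\}^{1/2}+C\epsilon_n .
\end{equation}
\end{lemma}

We now rescale by setting $W_n(h)=r^{-2}Q_n(rh)$. L\'evy's Brownian motion on $R^p$ is the continuous centered Gaussian field $B$ with $B(0)=0$ and $E\{B(h)-B(\tilde h)\}^2=\|h-\tilde h\|$. Let
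\[
\kappa=\{(\tau-\tau^2)f_0\}^{1/2}(2/\pi)^{1/4}.
\]

\begin{lemma}\label{lem3}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Fix $K>0$, and let $\mathcal S_n$ be any nonrandom, nonempty, compact subsets of $\{\|h\|\le K\}$. Then
\[
\sup_{h\in\mathcal S_n}W_n(h)=\frac{\kappa}{\sqrt p}\,E\max_{h\in\mathcal S_n}B(h)+o_p(1).
\]
\end{lemma}
\noindent
The covariance function of $W_n$ need not be isotropic, even asymptotically. The lemma holds because the directions in which isotropy fails are too few to change a maximum. It remains to evaluate the right-hand side.

\begin{lemma}\label{lem4}
Let $B$ be L\'evy's Brownian motion on $R^d$, let $\mathbb S$ be the unit sphere, and let $c_0=(27/2)^{1/4}$.

(i) As $d\to\infty$, $d^{-1/2}E\max_{\mathbb S}B\to c_0$. The same limit holds for the unit ball.

(ii) For each $\varepsilon\in(0,1)$ there are $\delta>0$ and $d_0$ with the following property. If $d\ge d_0$ and $\varphi$ is a $1$-Lipschitz function with mean zero under the uniform distribution on $\mathbb S$, then
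\[
E\max\{B(u):u\in\mathbb S,\ |\varphi(u)|\ge\varepsilon\}\le(c_0-\delta)\sqrt d,
\]
provided that the set is not empty.
\end{lemma}
\noindent
Part (i) will determine the length of the estimation error, and part (ii) its direction.

\section{Maximum score estimation}

Let $\widehat A$ be any measurable choice of half-space with $S_n(\widehat A)\ge\max_AS_n(A)-o_p(r^2)$. Exact maximizers are included, and no compact parameter set is imposed. When the coefficient of $V$ in $\widehat A$ is positive, we write $\widehat A=\{V+\widehat\theta^\top X>0\}$. This happens with probability tending to one, as shown in the proof of Theorem \ref{thm1}. Otherwise we set $\widehat\theta=0$. The constant $\sigma$ is defined in \eqref{main}. By Lemma \ref{lem1}, it is bounded away from zero and infinity.

\subsection{Estimation error and overfitting}

Lemmas \ref{lem1}--\ref{lem4} suggest that the best rescaled score at distance $rs$ from the truth is $\kappa c_0\sqrt s-g_0s^2/2$. This function is largest at $s=\sigma$, which leads to our first theorem.

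\begin{thm}\label{thm1}
If Assumptions \ref{a1} and \ref{a2} hold, then
\begin{align*}
\|\widehat\theta-\theta_0\|_\Gamma&=\sigma(p/n)^{1/3}\{1+o_p(1)\},\\
S(A_0)-S(\widehat A)&=\tfrac12g_0\sigma^2(p/n)^{2/3}\{1+o_p(1)\},\\
S_n(\widehat A)-S_n(A_0)&=\tfrac32g_0\sigma^2(p/n)^{2/3}\{1+o_p(1)\}.
\end{align*}
\end{thm}
\noindent
The last two quantities are the out-of-sample loss and the in-sample gain, and a penalty for model size should estimate their sum. In regular likelihood problems they are asymptotically equal. This gives the factor two in AIC and in the slope heuristics of Birg\'e and Massart (2007). For the score criterion, Theorem \ref{thm1} shows that the sum is $4/3$ times the in-sample gain.

\subsection{Limiting distributions and standard errors}

We next describe the whole error vector. Let $\Gamma^{jj}$ be the $j$th diagonal element of $\Gamma^{-1}$, let $\Phi$ be the standard normal distribution function, and define
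\[
t_j=\frac{n^{1/3}p^{1/6}(\widehat\theta_j-\theta_{0j})}{\sigma\sqrt{\Gamma^{jj}}}.
\]

\begin{thm}\label{thm2}
Suppose that Assumptions \ref{a1} and \ref{a2} hold.

(i) On an extension of the probability space there is $G\sim N(0,\Gamma^{-1})$ such that
\[
\|n^{1/3}p^{1/6}(\widehat\theta-\theta_0)-\sigma G\|_\Gamma\,/\,\|G\|_\Gamma\rightarrow_p0 .
\]

(ii) If the correlation matrix of $G$ has bounded largest eigenvalue, then there are nonrandom sets $J_n\subset\{1,\ldots,p\}$ with $|J_n|/p\to1$ and
\[
\max_{j\in J_n}\sup_x|P(t_j\le x)-\Phi(x)|\to0 .
\]
\end{thm}

The statistics $t_j$ involve $\sigma$, which depends on unknown densities. It can nevertheless be estimated without a bandwidth. Let $n_1=\lfloor n/3\rfloor$, and compute $\widehat\theta^{(1)}$ and $\widehat\theta^{(2)}$ from the first and second blocks of $n_1$ observations. Then put
\[
\widehat\sigma^2=\Big(\frac{n_1}{p}\Big)^{2/3}\frac1{2(n-2n_1)}\sum_{i>2n_1}\{X_i^\top(\widehat\theta^{(1)}-\widehat\theta^{(2)})\}^2 .
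\]
By Theorem \ref{thm2}(i), the two errors are close to independent Gaussian vectors. Hence $\|\widehat\theta^{(1)}-\widehat\theta^{(2)}\|_\Gamma^2=2\sigma^2(p/n_1)^{2/3}\{1+o_p(1)\}$. Since $E(\theta^\top X)^4\le C\|\theta\|_\Gamma^4$, Chebyshev's inequality for the third block gives $\widehat\sigma/\sigma\to_p1$. If the $U_j$ are uniformly sub-Gaussian, then $\Gamma$ may also be replaced by its sample version, because $p/n\to0$ (Vershynin, 2018, Section 4.6).

Section 4 shows that the exceptional coefficients in Theorem \ref{thm2}(ii) can exist. In Gaussian index models, however, a change in the variance takes care of every slope contrast. Write $\theta=(\alpha,\beta^\top)^\top$, where $\alpha$ is the intercept. We call $\widehat A$ equivariant if it commutes with invertible affine maps of the regressors $(V,Z)$. To obtain such a rule, take the lexicographically first optimal labeling $s_i\in\{-1,1\}$ of the sample. Then let $\widehat A=\{\ell>0\}$, where the affine function $\ell$ minimizes $\sum_i\ell(V_i,Z_i)^2$ subject to $s_i\ell(V_i,Z_i)\ge1$ for all $i$.

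\begin{thm}\label{thm3}
In addition to Assumptions \ref{a1} and \ref{a2}, suppose that $(V,Z)$ is Gaussian, that the conditional distribution of $e$ depends on $(V,Z)$ only through $T$, and that $\widehat A$ is equivariant. Let $\Omega=\cov(Z\mid T)$. Then, for any nonrandom nonzero vectors $c_n\in R^{p-1}$,
\[
\frac{n^{1/3}p^{1/6}c_n^\top(\widehat\beta-\beta_0)}{\sigma(c_n^\top\Omega^{-1}c_n)^{1/2}}\rightarrow_dN(0,1).
\]
\end{thm}

\section{Two examples}

\subsection{A probit model}

Let $\tau=1/2$ and $\alpha_0=0$, and let $V$, $e$ and the components of $Z$ be independent standard normal variables. Suppose that $\|\beta_0\|=b$ is fixed. Then $f_0=\{2\pi(1+b^2)\}^{-1/2}$ and $g_0=f_0/\sqrt{2\pi}$, so that
\[
\sigma^3=\frac{3\sqrt6\,\pi}{8}\sqrt{1+b^2}\qquad\text{and}\qquad\Omega^{-1}=I_{p-1}+\beta_0\beta_0^\top .
\]
For $b=1$, the misclassification rate of $\widehat A$ exceeds that of $A_0$ by about $0.287(p/n)^{2/3}$. Its training error is below that of $A_0$ by about $0.862(p/n)^{2/3}$.

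Now take $\beta_0=(b,0,\ldots,0)^\top$ with $b>0$. By Theorem \ref{thm3}, the statistic $t_j$ for the first slope has limiting variance $1+b^2$. This coefficient must therefore be left out of $J_n$. Moreover, all the other components of $Z$ are pure noise. Without them, the first slope is estimated at the rate $n^{1/3}$ with a nonnormal limit. With them, it is estimated at the faster rate $n^{1/3}p^{1/6}$ with a normal limit. The latter rate equals $(nr)^{1/2}$, the rate of the smoothed estimator of Horowitz (1992) with bandwidth $r$.

\subsection{Discrete regressors and heteroscedastic errors}

Let the components of $Z$ be independent random signs, let $V$ be an independent standard normal variable with density $\phi$, and let $\|\theta_0\|$ be bounded. Suppose that $e=s(Z)e_0$, where $s$ is any function with values in $[c,C]$. Here $e_0$ is independent of $(V,Z)$, has $\tau$th quantile zero, and has a bounded Lipschitz density $k$ with $k(0)>0$. Assumptions \ref{a1} and \ref{a2} hold with
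\[
f_0=E\phi(\theta_0^\top X),\qquad g_0=k(0)E\{\phi(\theta_0^\top X)/s(Z)\},\qquad\Gamma=I_p .
\]
Hence the intervals $\widehat\theta_j\pm1.96\,\widehat\sigma n^{-1/3}p^{-1/6}$ have limiting coverage 95\% for all but $o(p)$ of the coefficients. Neither $s$ nor $k$ has to be estimated.

\section{Discussion}

We have obtained the exact error, the exact excess risk and a Gaussian limit for the maximum score estimator when $p\to\infty$ and $p/n\to0$. Three questions remain. First, outside the setting of Theorem \ref{thm3}, we do not identify the set $J_n$, and we do not give the limit in the few directions in which the curvature differs from $g_0$. Second, independence of the $U_j$ is used only for a fourth moment bound, for Lemma \ref{lem1}(iii), and for a bivariate central limit theorem. Weakly dependent regressors may therefore be within reach. Third, exact maximization of the score is computationally difficult. Theorems \ref{thm1} and \ref{thm2} need only a maximizer up to $o_p(r^2)$, and it would be useful to know whether one can be found in polynomial time.

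\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix: technical proofs}

We use the following standard tools, which can be found in Boucheron et al.\ (2013) or Vershynin (2018): the inequalities of Hoeffding, Efron--Stein, Dudley and Sudakov--Fernique, Sudakov's minoration, and concentration for Gaussian maxima and for Lipschitz functions on the sphere. Constants may depend on $K$ where it appears. Assumption \ref{a1} gives $E(u^\top U)^2=\|u\|^2$ and $E(u^\top U)^4\le C\|u\|^4$. An $s$-separated subset of a ball of radius $R\ge s$ in $R^p$ has at most $(3R/s)^p$ points. Dudley's inequality therefore yields
\begin{equation}\label{modB}
E\sup_{\|h\|,\|\tilde h\|\le R,\ \|h-\tilde h\|\le s}|B(h)-B(\tilde h)|\le C\{ps\log(3R/s)\}^{1/2}.
\end{equation}
Write $w=f(0|Z)$. Conditioning on $Z$ and using Assumption \ref{a2}, we have
\begin{align}
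P\{A(u)\sd A(\tilde u)\}&\le C\|u-\tilde u\|,\label{sym1}\\
P\{A(u)\sd A(\tilde u)\}&=E\{w|(u-\tilde u)^\top U|\}+O(\|u\|^2+\|\tilde u\|^2).\label{sym2}
\end{align}

\begin{proof}[Proof of Lemma \ref{lem1}]
By \eqref{model}, the conditional distribution of $I(e<0)$ given $(V,Z)$ is Bernoulli with mean $\tau$. This proves the first statement of (i). The difference $\psi_\tau(Y^*)-\psi_\tau(e)=I(e<0)-I(e<-T)$ equals $\zeta$ when $T>0$ and $-\zeta$ when $T\le0$. On $A\sd A_0$, the function $I_A-I_{A_0}$ equals $-1$ when $T>0$ and $1$ when $T\le0$. Their product is thus $-\zeta I_{A\sd A_0}$, and the two identities follow.

We next prove (ii). Put $v=a(Z)w$. We have $D(A)=E\{|m(T,Z)|I_{A\sd A_0}\}$, and Assumption \ref{a2} gives
\begin{equation}\label{mf}
|m(t,Z)f(t|Z)-vt|\le Ct^2 .
\end{equation}
Integrating between $0$ and $-u^\top U$ proves the expansion of $D(u)$. By the Paley--Zygmund inequality, $P(|u^\top U|\ge\|u\|/2)\ge c_1>0$. Choose $x_0>0$ such that $P(v<x_0)\le c_1/2$ for all $n$. Then
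\begin{equation}\label{small}
P(v\ge x_0,\ |u^\top U|\ge\|u\|/2)\ge c_1/2 .
\end{equation}
When $v\ge x_0$, \eqref{mf} shows that $|m(t,Z)|f(t|Z)\ge x_0|t|/2$ for $|t|\le x_0/(2C)$. Together with \eqref{small}, this gives $D(u)\ge c\min(\|u\|^2,1)$. If $A$ is not of the form $A(u)$, its coefficient of $V$ is not positive. For each $Z$, the set $A\sd A_0$ then contains either $\{T>0\}$ or $\{T<0\}$, and so $D(A)\ge c$.

The first statement of (iii) follows from \eqref{small} and the bounds $v\le Cw$ and $w\le C$. The entries of $H-g_0I_p$ are $\cov(v,U_jU_l)$. The variables $U_jU_l$ with $j<l$ are centered and orthonormal. The variables $U_j^2-1$ are centered and orthogonal, with bounded variances. Bessel's inequality for each family shows that the sum of the squared entries is at most $C\var(v)\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
We use the relative deviation inequality of Vapnik and Chervonenkis (see Boucheron et al., 2005, Theorem 5.1) in the following form. Suppose that a class of events picks out at most $N$ subsets from any $2n$ points, and let $x=n^{-1}\log(8N/\delta)$. Then, with probability at least $1-\delta$, the empirical measure $P_n$ satisfies $|P_n(F)-P(F)|\le C[\{P(F)x\}^{1/2}+x]$ for all $F$ in the class.

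By Sauer's lemma, $\log N\le Cn\epsilon_n$ for the class of half-spaces, for the class of sets $A\sd\tilde A$, and for the class of events $(A\sd A_0)\cap\{\zeta=1\}$. Take $\delta=\exp(-p)$. The third class gives \eqref{drift}. The second class and \eqref{sym1} give
\begin{equation}\label{ham}
P_n\{A(u)\sd A(\tilde u)\}\le C(\|u-\tilde u\|+\epsilon_n)\quad\text{for all }u,\tilde u,
\end{equation}
with probability tending to one. This event depends only on the regressors. By Lemma \ref{lem1}(i), the $\psi_\tau(e_i)$ remain independent and centered when the regressors are fixed. Hoeffding's inequality and a union bound then give $\sup_A|Q_n(A)|=O_p(\epsilon_n^{1/2})=o_p(1)$.

Now fix regressors that satisfy \eqref{ham}, and take a maximal $\epsilon_n$-separated subset of the ball of radius $R$. Moving $u$ to a nearest point of this subset changes $Q_n(u)$ by at most $C\epsilon_n$. On the subset, $Q_n(u)-Q_n(\tilde u)$ is sub-Gaussian with variance proxy $C\|u-\tilde u\|/n$. By Dudley's inequality, the expected largest increment over pairs within distance $3s$ is at most
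\[
\frac C{\sqrt n}\int_0^{\sqrt{3s}}\{p\log(1+2R/x^2)\}^{1/2}dx\le C\Big\{\frac{ps\log(3R/s)}n\Big\}^{1/2}.
\]
This proves \eqref{mod}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3}]
Fix $s\in(0,K)$, and let $\mathcal N$ be a maximal $s$-separated subset of $\mathcal S_n$. Then $\log|\mathcal N|\le p\log(3K/s)$. Recall that $p/n=r^3$. By \eqref{mod} and \eqref{modB}, replacing $\mathcal S_n$ by $\mathcal N$ changes each side of the assertion by at most $C\{s\log(3K/s)\}^{1/2}+o(1)$. For the left-hand side, this bound holds in conditional mean with probability tending to one. Since $s$ is arbitrary, it suffices to prove the assertion for $\mathcal N$.

\medskip\noindent
\emph{Step 1: passage to a Gaussian process.} We apply Lindeberg's method to a smoothed maximum, as in Chatterjee (2005) and Carmona and Hu (2006). Write $W_n=\sum_{i=1}^n\omega_i$, where
\[
\omega_i(h)=(r/p)\,\psi_\tau(e_i)(I_{A(rh)}-I_{A_0})(V_i,Z_i),\qquad h\in\mathcal N .
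\]
These vectors are independent and centered. Moreover, $|\omega_i(h)|\le r/p$, and $P\{\omega_i(h)\ne0\}\le Cr$ by \eqref{sym1}. Let $\gamma_1,\ldots,\gamma_n$ be independent centered Gaussian vectors with the same covariance matrix, independent of the data, and put $G_n=\sum_i\gamma_i$. Define
\[
F(x)=\lambda^{-1}\log\sum_{h\in\mathcal N}\exp\{\lambda x(h)\},\qquad\lambda=pr^{-1/4}.
\]
Then $0\le F(x)-\max_{\mathcal N}x\le r^{1/4}\log(3K/s)\to0$.

For given $x$, let $\langle\cdot\rangle$ denote the average over $\mathcal N$ with weights proportional to $\exp\{\lambda x(h)\}$. The third derivative of $t\mapsto F(x+ty)$ is $\lambda^2$ times the third central moment of $y$ under the weights belonging to $x+ty$. By Jensen's inequality, its absolute value is at most
\begin{equation}\label{third}
8\lambda^2\frac{\langle|y|^3\exp(\lambda ty)\rangle}{\langle\exp(\lambda ty)\rangle}
\le8\lambda^2\langle|y|^3\exp(\lambda ty)\rangle\langle\exp(-\lambda ty)\rangle .
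\end{equation}
If $y$ is independent of $x$, the mean of \eqref{third} is at most
\[
8\lambda^2\max_{h,\tilde h}E\big(|y(h)|^3\exp[\lambda t\{y(h)-y(\tilde h)\}]\big).
\]
Let $0\le t\le1$. For $y=\omega_i$, this is at most $C\lambda^2r^4/p^3$, since $\lambda|\omega_i(h)|\le1$. For $y=\gamma_i$, the standard deviations are at most $Cr^{3/2}/p$, and the Cauchy--Schwarz inequality gives the same bound.

We replace the $\omega_i$ by the $\gamma_i$ one at a time and expand to second order around the sum of the other terms. The first two orders cancel in expectation. Hence
\[
|EF(W_n)-EF(G_n)|\le Cn\lambda^2r^4/p^3=Cr^{1/2}.
\]
With the weights belonging to $x=W_n-\omega_i$, we also have
\[
|F(W_n)-F(x)|=\lambda^{-1}|\log\langle\exp(\lambda\omega_i)\rangle|\le C\langle|\omega_i|\rangle .
\]
The Efron--Stein inequality gives $\var\{F(W_n)\}\le Cnr^3/p^2=C/p$. Consequently,
\begin{equation}\label{step1}
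\max_{\mathcal N}W_n=E\max_{\mathcal N}G_n+o_p(1).
\end{equation}
By Lemma \ref{lem1}(i) and \eqref{sym2}, uniformly on $\mathcal N$,
\begin{equation}\label{incr}
pE\{G_n(h)-G_n(\tilde h)\}^2=(\tau-\tau^2)E\{w|(h-\tilde h)^\top U|\}+O(r).
\end{equation}

\medskip\noindent
\emph{Step 2: the directions in which isotropy fails.} Fix $\varepsilon>0$. We claim that there are $\eta>0$ and vectors $u_1,\ldots,u_k$ of norm at most $2K$, with $\eta$ fixed and $k$ bounded in $n$, such that
\begin{equation}\label{iso}
|E(w|u^\top U|)-f_0\sqrt{2/\pi}\,\|u\||\le\varepsilon
\end{equation}
whenever $\|u\|\le2K$ and
\begin{equation}\label{generic}
\|u\|_\infty\le\eta\qquad\text{and}\qquad|u^\top u_j|\le\eta\quad(j=1,\ldots,k).
\end{equation}

Let $\mathcal U_\eta=\{u:\|u\|\le2K,\ \|u\|_\infty\le\eta\}$. There is a function $\rho(\eta)$, free of $n$ and tending to zero with $\eta$, such that for $u,\tilde u\in\mathcal U_\eta$,
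\[
|E|u^\top U|-\sqrt{2/\pi}\,\|u\||\le\rho(\eta),
\qquad
|\cov(|u^\top U|,|\tilde u^\top U|)|\le\rho(\eta)\ \text{ if }|u^\top\tilde u|\le\eta .
\]
Indeed, take any sequence of such vectors with $\eta\to0$, and pass to a subsequence along which their norms converge. The constant coordinate of $U$ contributes at most $\eta$. By Lyapunov's theorem, the projections converge to centered normal variables, which are independent in the second case. The bounded fourth moments give convergence of the moments in question.

Call $u\in\mathcal U_\eta$ bad if $|\cov(w,|u^\top U|)|>\varepsilon/2$. For small $\eta$, every $u\in\mathcal U_\eta$ that is not bad satisfies \eqref{iso}. Suppose that $u_1,\ldots,u_k$ are bad and $|u_j^\top u_l|\le\eta$ for $j\ne l$. With suitable signs,
\[
k\varepsilon/2\le\cov\Big(w,\sum_j\pm|u_j^\top U|\Big)\le C\{4K^2k+k^2\rho(\eta)\}^{1/2}.
\]
For small $\eta$ this forces $k\le C/\varepsilon^2$. Take a longest sequence of this kind. No bad vector can be appended to it, so no bad vector satisfies \eqref{generic}. The claim follows.

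\medskip\noindent
\emph{Step 3: comparison with $B$.} Let $\chi(x)=\mathrm{sign}(x)(|x|-\eta/4)_+$. With new independent standard normal variables $N_l$, $\tilde N_j$ and $N^*_h$, define on $\mathcal N$
\[
R_n(h)=\frac M{\sqrt p}\Big\{\sum_{l=1}^pN_l\chi(h_l)+\sum_{j=1}^k\tilde N_ju_j^\top h\Big\}+\Big(\frac\varepsilon p\Big)^{1/2}N^*_h .
\]
For $h\ne\tilde h$, we have $pE\{R_n(h)-R_n(\tilde h)\}^2\ge2\varepsilon$. If $u=h-\tilde h$ violates \eqref{generic}, this quantity is also at least $M^2\eta^2/4$. Both \eqref{incr} and $\kappa^2\|h-\tilde h\|$ are bounded by a constant, and we choose $M$ so that $M^2\eta^2/4$ exceeds it. In view of \eqref{iso}, for large $n$ and all $h,\tilde h\in\mathcal N$,
\[
\big|E\{G_n(h)-G_n(\tilde h)\}^2-\kappa^2\|h-\tilde h\|/p\big|\le E\{R_n(h)-R_n(\tilde h)\}^2 .
\]
Apply the Sudakov--Fernique inequality to $G_n$ and $\kappa p^{-1/2}B+R_n$, and then to $\kappa p^{-1/2}B$ and $G_n+R_n$. This gives
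\[
|E\max_{\mathcal N}G_n-\kappa p^{-1/2}E\max_{\mathcal N}B|\le E\max_{\mathcal N}R_n .
\]
Since $\sum_l|\chi(h_l)|\le4K^2/\eta$ and $k$ is bounded, the right-hand side is at most
\[
O\{(p^{-1}\log p)^{1/2}\}+\{2\varepsilon\log(3K/s)\}^{1/2}.
\]
As $\varepsilon$ is arbitrary, \eqref{step1} proves the assertion for $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4}]
We first state the ground state formula (Chen and Sen, 2017, Theorem 1; Jagannath and Tobasco, 2017). Let $\nu$ be a polynomial of degree at least two with nonnegative coefficients and $\nu(0)=0$. Let $B_\nu$ be the centered Gaussian field on $\mathbb S$ with covariance $\nu(u^\top\tilde u)$. Then
\begin{equation}\label{gs}
\lim_{d\to\infty}\frac{E\max_{\mathbb S}B_\nu}{\sqrt d}=\mathcal G(\nu)
:=\frac12\inf_y\Big[\nu'(0)y(0)+\int_0^1\Big\{\nu''(q)y(q)+\frac1{y(q)}\Big\}dq\Big],
\end{equation}
where $y$ ranges over the positive, continuous, nonincreasing, concave functions on $[0,1]$. In the cited papers the linear term is a fixed external field of squared strength $\nu'(0)$. A Gaussian linear term gives the same limit, by rotation invariance and because a standard normal vector in $R^d$ has length $\sqrt d+O(1)$ in mean.

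On $\mathbb S$, the covariance of $B$ is $1-\|u-\tilde u\|/2=1-2^{-1/2}+\xi(u^\top\tilde u)$, where
\[
\xi(q)=2^{-1/2}(1-\sqrt{1-q}).
\]
The Taylor coefficients of $\xi$ are nonnegative and summable. Let $\xi_J$ be its Taylor polynomial of degree $J$. Then $B$ is distributed as the sum of three independent fields: a centered constant field, $B_{\xi_J}$, and a remainder. The increments of the remainder have variance at most $\min[\|u-\tilde u\|,4\{\xi(1)-\xi_J(1)\}]$. By Dudley's inequality, its expected maximum is at most $\delta_J\sqrt d$, where $\delta_J\to0$ does not depend on $d$. Hence
\[
0\le E\max_{\mathbb S}B-E\max_{\mathbb S}B_{\xi_J}\le\delta_J\sqrt d,
\]
and it suffices to show that $\mathcal G(\xi_J)\to c_0$. The calculation parallels the case of full replica symmetry breaking in Chen and Sen (2017).

We have $\xi'(q)=2^{-3/2}(1-q)^{-1/2}$ and $\xi''(q)=2^{-5/2}(1-q)^{-3/2}$. The ratio $\xi'(q)/q$ is smallest at $q_0=2/3$, where it equals $\xi''(q_0)$. Moreover,
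\begin{equation}\label{c0}
q_0\sqrt{\xi''(q_0)}+\int_{q_0}^1\sqrt{\xi''(q)}\,dq=(2+4)\,3^{-1/4}2^{-5/4}=c_0 .
\end{equation}
The function $y_*(q)=\{\xi''(\max(q,q_0))\}^{-1/2}$ is nonincreasing and concave. For $\nu=\xi$ and $y=y_*$, the bracket in \eqref{gs} equals $2c_0$. Since $\xi_J'(0)=\xi'(0)$ and $\xi_J''\le\xi''$, the choice $y=y_*+t$ with $t\downarrow0$ gives $\mathcal G(\xi_J)\le c_0$.

For the reverse bound, let $b_J=\inf_{0<q\le q_0}\xi_J'(q)/q$. Then $b_J\to\xi''(q_0)$, because $\xi_J'/\xi'\to1$ uniformly on $[0,q_0]$. On this interval, a positive nonincreasing $y$ is a mixture of indicators of intervals $[0,q]$. Therefore
\[
\xi_J'(0)y(0)+\int_0^{q_0}\xi_J''(q)y(q)dq\ge b_J\int_0^{q_0}y(q)dq .
\]
The inequality $by+1/y\ge2\sqrt b$ now gives $\mathcal G(\xi_J)\ge q_0\sqrt{b_J}+\int_{q_0}^1\{\xi_J''(q)\}^{1/2}dq$. By \eqref{c0} and monotone convergence, this tends to $c_0$. Thus (i) holds for the sphere. The unit ball of $R^d$ is the image of the unit sphere of $R^{d+1}$ under a contraction, so the Sudakov--Fernique inequality extends (i) to the ball.

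We turn to (ii). Let $\mathcal T=\{u\in\mathbb S:B(u)\ge\max_{\mathbb S}B-2\delta\sqrt d\}$, with $\delta$ to be chosen. We bound the size of $\mathcal T$ by adding an independent copy $\tilde B$ of $B$, a device used by Ding et al.\ (2015). For $t>0$,
\[
\max_{\mathbb S}(B+t\tilde B)\ge\max_{\mathbb S}B-2\delta\sqrt d+t\max_{\mathcal T}\tilde B,
\]
while $B+t\tilde B$ has the law of $(1+t^2)^{1/2}B$. Taking expectations with $t=\sqrt\delta$ and using (i), we get $E\max_{\mathcal T}\tilde B\le C\sqrt{\delta d}$. Let $N$ be the size of a largest $(\varepsilon/2)$-separated subset of $\mathcal T$. Sudakov's minoration, applied given $B$, yields $E(\varepsilon\log N)^{1/2}\le C\sqrt{\delta d}$. Hence, for an absolute constant $C_1$,
\[
P(\log N>C_1\delta d/\varepsilon)\le1/4 .
\]

Let $\mathcal A=\{u\in\mathbb S:|\varphi(u)|\ge\varepsilon\}$, and let $O$ be a uniformly distributed rotation independent of $B$. Then $O\mathcal T$ has the law of $\mathcal T$. If $O\mathcal T$ meets $\mathcal A$, then $|\varphi(Ou)|\ge\varepsilon/2$ for one of the $N$ separated points $u$. For a fixed $u$, this has probability at most $2\exp(-c_2\varepsilon^2d)$, by concentration on the sphere. With $\delta=c_2\varepsilon^3/(2C_1)$, we obtain
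\[
P(\mathcal T\cap\mathcal A\ne\emptyset)\le1/4+2\exp(-c_2\varepsilon^2d/2).
\]
Thus, for large $d$, $\max_{\mathcal A}B\le\max_{\mathbb S}B-2\delta\sqrt d$ with probability at least $1/2$. Each maximum has variance at most one. It follows that $E\max_{\mathcal A}B\le E\max_{\mathbb S}B-2\delta\sqrt d+C$, and (i) gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first obtain the rate. By Lemma \ref{lem1}(i) and \eqref{drift}, with probability tending to one,
\begin{equation}\label{basic}
D(\widehat A)/2\le Q_n(\widehat A)+r^2 .
\end{equation}
Lemma \ref{lem2} then gives $D(\widehat A)=o_p(1)$. By Lemma \ref{lem1}(ii), with probability tending to one, $\widehat A=A(\widehat u)$ for some $\widehat u$ with $\|\widehat u\|\le1$. Put
\[
\widehat h=\widehat u/r=L^\top(\widehat\theta-\theta_0)/r .
\]
If $2^{j-1}<\|\widehat h\|\le2^j$ and $j$ is large, then \eqref{basic} requires $\sup_{\|u\|\le2^jr}Q_n(u)\ge c4^jr^2$. By \eqref{mod} with $s=R=2^jr$, the conditional mean of this supremum is at most $C2^{j/2}r^2$. Markov's inequality and summation over $j$ show that $\|\widehat h\|=O_p(1)$.

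We may therefore work on the event $\|\widehat h\|\le K$, where $K>\sup_n\sigma$ is fixed but arbitrarily large. By passing to subsequences, we may also assume that $\kappa$, $g_0$ and $\sigma$ have positive limits. Lemma \ref{lem1} and \eqref{drift} give, uniformly in $\|h\|\le K$,
\begin{equation}\label{local}
r^{-2}\{S_n(rh)-S_n(A_0)\}=W_n(h)-h^\top Hh/2+o_p(1).
\end{equation}

Let $\mathcal V$ be spanned by the eigenvectors of $H$ whose eigenvalues differ from $g_0$ by more than $p^{-1/4}$. By Lemma \ref{lem1}(iii), $\dim\mathcal V\le C\sqrt p$. Write $h=h_{(1)}+h_{(2)}$, with $h_{(1)}\in\mathcal V$ and $h_{(2)}\in\mathcal V^\perp$. Uniformly in $\|h\|\le K$,
\begin{equation}\label{quad}
h^\top Hh=h_{(1)}^\top Hh_{(1)}+g_0\|h_{(2)}\|^2+o(1).
\end{equation}
Let $\Lambda(t)=\kappa c_0\sqrt t-g_0t^2/2$. Its unique maximizer satisfies
\[
t^3=\frac{\kappa^2c_0^2}{4g_0^2}=\Big(\frac{27}{16\pi}\Big)^{1/2}\frac{(\tau-\tau^2)f_0}{g_0^2}=\sigma^3 .
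\]
Thus $\kappa c_0\sqrt\sigma=2g_0\sigma^2$ and $\Lambda(\sigma)=3g_0\sigma^2/2$. Apply Lemmas \ref{lem3} and \ref{lem4}(i) to the sphere of radius $\sigma$ in $\mathcal V^\perp$, noting that $B(\sigma\,\cdot)$ has the law of $\sqrt\sigma B$. With \eqref{local}, \eqref{quad} and the definition of $\widehat A$, this yields
\begin{equation}\label{lower}
W_n(\widehat h)-\widehat h^\top H\widehat h/2\ge\Lambda(\sigma)-o_p(1).
\end{equation}

We next show that moving in $\mathcal V$ does not increase the maximum of the noise. Fix $t\in[0,K]$. For $x\in\mathcal V$ with $\|x\|\le K$, let
\[
M(x)=\max\{B(x+z):z\in\mathcal V^\perp,\ \|z\|\le t\}.
\]
The increments of $B$ are stationary, so $EM(x)=EM(0)=\{c_0+o(1)\}\sqrt{tp}$. In addition, $M(x)-EM(x)$ is sub-Gaussian with variance proxy $2K$. Taking an $s$-net of the values of $x$ and using \eqref{modB}, we get
\[
E\sup_xM(x)\le EM(0)+C\{\sqrt p\,\log(3K/s)\}^{1/2}+C\{ps\log(6K/s)\}^{1/2}.
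\]
Since $s$ is arbitrary, $E\sup_xM(x)\le c_0\sqrt{tp}+o(\sqrt p)$. By Lemma \ref{lem3}, the supremum of $W_n$ over $\{\|h\|\le K,\ \|h_{(2)}\|\le t\}$ is at most $\kappa c_0\sqrt t+o_p(1)$. Applying this on an arbitrarily fine finite grid of values of $t$, we conclude that
\begin{equation}\label{upper}
W_n(h)\le\kappa c_0\|h_{(2)}\|^{1/2}+o_p(1)\quad\text{uniformly in }\|h\|\le K .
\end{equation}

Equations \eqref{quad}, \eqref{lower} and \eqref{upper} imply
\[
\Lambda(\sigma)\le\Lambda(\|\widehat h_{(2)}\|)-c\|\widehat h_{(1)}\|^2+o_p(1).
\]
Hence $\|\widehat h_{(1)}\|=o_p(1)$ and $\|\widehat h_{(2)}\|=\sigma+o_p(1)$. The same three equations then give
\begin{equation}\label{three}
\|\widehat h\|=\sigma+o_p(1),\quad
\widehat h^\top H\widehat h=g_0\sigma^2+o_p(1),\quad
W_n(\widehat h)=\kappa c_0\sqrt\sigma+o_p(1).
\end{equation}
The three assertions follow from \eqref{three}, Lemma \ref{lem1} and \eqref{local}.
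\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\widehat z=\widehat h/\|\widehat h\|$, and take it to be a fixed unit vector when this ratio is undefined. By \eqref{three}, $\|\widehat h-\sigma\widehat z\|=o_p(1)$. Hence \eqref{mod} gives
\[
W_n(\sigma\widehat z)=\kappa c_0\sqrt\sigma+o_p(1).
\]
Let $\varphi_n$ be any $1$-Lipschitz functions on the unit sphere of $R^p$ with mean zero, and let $\varepsilon\in(0,1)$. By Lemmas \ref{lem3} and \ref{lem4}(ii),
\[
\sup\{W_n(\sigma z):\|z\|=1,\ |\varphi_n(z)|\ge\varepsilon\}\le\kappa(c_0-\delta)\sqrt\sigma+o_p(1).
\]
Therefore $P\{|\varphi_n(\widehat z)|\ge\varepsilon\}\to0$. As $|\varphi_n|\le2$, it follows that $E\varphi_n(\widehat z)\to0$.

The sequence $\varphi_n$ was arbitrary. By the Kantorovich--Rubinstein theorem, an extension of the probability space carries a uniformly distributed unit vector $z$ with $E\|\widehat z-z\|\to0$. Multiply $z$ by an independent chi variable with $p$ degrees of freedom to obtain $g\sim N(0,I_p)$. Then $\|g\|/\sqrt p\to_p1$, and
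\[
\Delta=\sqrt p\,\widehat h-\sigma g\quad\text{satisfies}\quad\|\Delta\|=o_p(\sqrt p).
\]
Since $\sqrt p\,\widehat h=n^{1/3}p^{1/6}L^\top(\widehat\theta-\theta_0)$, part (i) holds with $G=(L^\top)^{-1}g$.

For part (ii), let $l_j$ be the $j$th column of $L^{-1}$, scaled to unit length. The Gram matrix of $l_1,\ldots,l_p$ is the correlation matrix of $G$, and $t_j=l_j^\top g+l_j^\top\Delta/\sigma$. The eigenvalue condition gives $p^{-1}\sum_j(l_j^\top\Delta)^2\le C\|\Delta\|^2/p=o_p(1)$. By bounded convergence,
\[
\delta_n=\frac1p\sum_{j=1}^pE\min(|l_j^\top\Delta|,1)\to0 .
\]
Let $J_n$ consist of the $j$ for which $E\min(|l_j^\top\Delta|,1)\le\sqrt{\delta_n}$. Then $|J_n|\ge p(1-\sqrt{\delta_n})$, and $l_j^\top\Delta\to_p0$ uniformly in $j\in J_n$. Each $l_j^\top g$ is standard normal, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We combine Theorems \ref{thm1} and \ref{thm2} with a rotation argument of the kind used by El Karoui et al.\ (2013). Write $Z=\mu+bT+\Omega^{1/2}\tilde U$, where $\mu$ and $b$ are fixed vectors and $\tilde U\sim N(0,I_{p-1})$ is independent of $(T,e)$. The matrix $\Omega$ is nonsingular, because $(T,Z)$ has a density. With $\widehat\delta=\widehat\beta-\beta_0$,
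\[
\|\widehat\theta-\theta_0\|_\Gamma^2=\{(\widehat\theta-\theta_0)^\top EX\}^2+(b^\top\widehat\delta)^2\var(T)+\widehat\delta^\top\Omega\widehat\delta .
\]
The first two terms on the right are squares of nonrandom linear functionals of $\widehat\theta-\theta_0$, each of norm at most one with respect to $\|\cdot\|_\Gamma$. By Theorem \ref{thm2}(i), they are $o_p(r^2)$. Also $\var(T)\ge c$, since $T$ has a bounded density. Hence Theorem \ref{thm1} gives
\begin{equation}\label{rot}
b^\top\widehat\delta=o_p(1)\qquad\text{and}\qquad\|\Omega^{1/2}\widehat\delta\|=\sigma r\{1+o_p(1)\}.
\end{equation}

Express $\widehat A$ in the coordinates $(T,\tilde U)$. If the coefficient of $T$ is positive, scale it to one and let $\widehat y$ be the coefficient vector of $\tilde U$. Otherwise set $\widehat y=0$. Applying one rotation to all the $\tilde U_i$, with the $T_i$ and $Y_i$ held fixed, is an affine map of the regressors that preserves the law of the data. By equivariance, it rotates $\widehat y$. Thus $\widehat y$ is spherically symmetric.

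By \eqref{rot}, with probability tending to one,
\[
\widehat y=\Omega^{1/2}\widehat\delta/(1+b^\top\widehat\delta)\ne0,
\]
and $\|\widehat y\|=\sigma r\{1+o_p(1)\}$. Consequently,
\[
c_n^\top\widehat\delta=\sigma r\{1+o_p(1)\}\,(\Omega^{-1/2}c_n)^\top\widehat y/\|\widehat y\| .
\]
Given $\widehat y\ne0$, the vector $\widehat y/\|\widehat y\|$ is uniform on the unit sphere of $R^{p-1}$. Its projection on any fixed unit vector, multiplied by $\sqrt p$, converges in distribution to $N(0,1)$. Since $\sqrt p/r=n^{1/3}p^{1/6}$, the theorem follows.
\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. \emph{Econometrica} 73, 1175--1204.

Arlot, S. (2019). Minimal penalties and the slope heuristics: a survey. \emph{Journal de la Soci\'et\'e Fran\c caise de Statistique} 160(3), 1--106.

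Birg\'e, L. and Massart, P. (2007). Minimal penalties for Gaussian model selection. \emph{Probability Theory and Related Fields} 138, 33--73.

Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: a survey of some recent advances. \emph{ESAIM: Probability and Statistics} 9, 323--375.

Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.

Boucheron, S. and Massart, P. (2011). A high-dimensional Wilks phenomenon. \emph{Probability Theory and Related Fields} 150, 405--433.

Carmona, P. and Hu, Y. (2006). Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Annales de l'Institut Henri Poincar\'e (B)} 42, 215--222.

Cattaneo, M. D., Jansson, M. and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. \emph{Econometrica} 88, 2203--2219.

Chatterjee, S. (2005). A simple invariance theorem. arXiv:math/0508213.

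Chen, W.-K. and Sen, A. (2017). Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Communications in Mathematical Physics} 350, 129--173.

Ding, J., Eldan, R. and Zhai, A. (2015). On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Annals of Probability} 43, 3468--3493.

El Karoui, N., Bean, D., Bickel, P. J., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. \emph{Proceedings of the National Academy of Sciences} 110, 14557--14562.

Horowitz, J. L. (1992). A smoothed maximum score estimator for the binary response model. \emph{Econometrica} 60, 505--531.

Jagannath, A. and Tobasco, I. (2017). Low temperature asymptotics of spherical mean field spin glasses. \emph{Communications in Mathematical Physics} 352, 979--1017.

Kim, J. and Pollard, D. (1990). Cube root asymptotics. \emph{Annals of Statistics} 18, 191--219.

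Klimovsky, A. (2012). High-dimensional Gaussian fields with isotropic increments seen through spin glasses. \emph{Electronic Communications in Probability} 17.

Li, G., Li, Y. and Tsai, C.-L. (2015). Quantile correlations and quantile autoregressive modeling. \emph{Journal of the American Statistical Association} 110, 246--261. arXiv:1209.6487.

Liu, N., Liu, Y., Sasaki, Y. and Wan, Y. (2026). Root-$n$ asymptotically normal maximum score estimation. arXiv:2604.13399.

Manski, C. F. (1975). Maximum score estimation of the stochastic utility model of choice. \emph{Journal of Econometrics} 3, 205--228.

Manski, C. F. (1985). Semiparametric analysis of discrete response: asymptotic properties of the maximum score estimator. \emph{Journal of Econometrics} 27, 313--333.

Massart, P. and N\'ed\'elec, \'E. (2006). Risk bounds for statistical learning. \emph{Annals of Statistics} 34, 2326--2366.

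M\'ezard, M. and Parisi, G. (1992). Manifolds in random media: two extreme cases. \emph{Journal de Physique I} 2, 2231--2242.

Mukherjee, D., Banerjee, M. and Ritov, Y. (2021). Optimal linear discriminators for the discrete choice model in growing dimensions. \emph{Annals of Statistics} 49, 3324--3357.

Seo, M. H. and Otsu, T. (2018). Local M-estimation with discontinuous criterion for dependent and limited observations. \emph{Annals of Statistics} 46, 344--369.

Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proceedings of the National Academy of Sciences} 116, 14516--14525.

Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

\endgroup
\end{document}
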